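\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\fn}[1]{\Vert #1\Vert_{\mathrm F}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\sCGAL}{\textsf{SketchyCGAL}}
\newcommand{\alg}{\textsf{AnchorSDP}}

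\title{The Pass Complexity of Storage-Optimal Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A storage-optimal solver for a semidefinite program (SDP) keeps little in memory and rereads the data many times. This paper determines how many readings it needs. For a normalized trace-constrained SDP with an $n\times n$ variable and $d$ constraints, we compute a near-best rank-$r$ approximation of an $\eps$-optimal point in $\tO(1/\eps)$ passes with storage $\tO(d+rn)+\poly(\eps^{-1}\log n)$. The guarantee for \sCGAL\ is $\tO(\eps^{-5/2})$ passes. Conversely, every randomized algorithm with at most $c\,n^2\eps^4$ bits of storage needs $\Omega(1/\eps)$ passes. The lower bound is unconditional, and it does not restrict what the algorithm computes. The same argument shows that the Lanczos and conjugate gradient rates are optimal, up to logarithms, among all low-storage streaming algorithms.
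\end{abstract}

\section{Motivation}

Yurtsever, Tropp, Fercoq, Udell, and Cevher \cite{YTFUC} showed that an SDP can be solved to moderate accuracy with about as much storage as the answer occupies. Their method, \sCGAL, pays for this economy by returning to the data again and again. They prove that $\tO(\eps^{-5/2})$ visits suffice for accuracy $\eps$. In experiments, they observe that the error decays like $1/t$ in the iteration count $t$, and they leave this rate unexplained.

We ask about the problem rather than about one method. Can any storage-optimal algorithm guarantee the rate $1/t$ on every instance? Can any do better? When the cost is the number of passes over the data, the answers are yes and no, up to logarithmic factors.

\subsection{Example: The smallest eigenvector}

The simplest SDP has no constraints besides the trace. Given a symmetric $n\times n$ matrix $H$ with $\norm{H}\le1$, it asks for a unit vector $z$ with
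\begin{equation}\label{eq:eig}
z^*Hz\le\lambda_{\min}(H)+\eps .
\end{equation}
This is also the inner problem of \sCGAL. The randomized Lanczos method solves it with $\tO(\eps^{-1/2})$ matrix--vector products \cite{KW}, and it can be run with a few vectors of storage \cite{YTFUC}.

\subsubsection{What else could a pass do?}

Each product is one pass over the entries of $H$. The count is known to be near-optimal among methods that see only products \cite{SER}. But a pass can do much more. It can sample entries, hash them, or apply nonlinear maps to them. A method could also use far more than $O(n)$ storage while staying well below $n^2$.

\begin{quote}
\emph{Can a cleverer use of each pass, or a larger memory, beat the Krylov rate?}
\end{quote}

\subsubsection{Krylov rates are optimal}

It cannot, unless the memory is nearly quadratic.

\begin{theorem}[Eigenvectors and linear systems]\label{thm:krylov}
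There is an absolute constant $c>0$ with the following properties. Consider a randomized streaming algorithm with $S$ bits of storage that succeeds on each input with probability at least $1/2$.
\begin{enumerate}
\item If it solves \eqref{eq:eig}, where $\eps\le c$ and $S\le c\,n^2\eps^2$, then it makes at least $c\,\eps^{-1/2}$ passes.
\item If it solves $n\times n$ positive-definite systems with condition number at most $\kappa$ to relative $\ell_2$ error $1/4$, where $\kappa\ge1/c$ and $S\le c\,n^2/\kappa^2$, then it makes at least $c\sqrt{\kappa}$ passes.
\end{enumerate}
\end{theorem}

\subsection{A model problem}

Let $\Delta_n$ be the set of real $n\times n$ positive-semidefinite (psd) matrices with trace one. Given symmetric matrices $C,A_1,\dots,A_d$ and a vector $b\in\R^d$, define $\cA X=(\ip{A_i}{X})_{i=1}^d$. We study the model problem of \cite{YTFUC}:
\begin{equation}\label{eq:sdp}
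\text{minimize}\quad\ip{C}{X}\qquad\text{subject to}\quad \cA X=b,\quad X\in\Delta_n .
\end{equation}
Let $X_\star$ be a solution and $p_\star$ the optimal value. An instance is \emph{normalized} if it is feasible, if $\fn{C}\le1$ and $\norm{\cA}\le1$, and if there is a multiplier $y_\star$ with $\norm{y_\star}\le1$ such that
\begin{equation}\label{eq:saddle}
\ip{C}{X}+\ip{y_\star}{\cA X-b}\ge p_\star\qquad\text{for all }X\in\Delta_n .
\end{equation}
The bounds on $C$, $\cA$, and the trace follow the scaling recommended in \cite[Sec.~7.1.1]{YTFUC}. The constants in that paper also depend on $\norm{y_\star}$. If we know only that $\norm{y_\star}\le\rho$ for some $\rho>1$, we divide $C$ and $\eps$ by $\rho$.

\subsection{Two obstacles}

Accelerated methods solve \eqref{eq:sdp} in $\tO(1/\eps)$ iterations \cite{Nem04,Nes07}, but their iterates are full matrices. Methods that add one rank-one matrix per iteration save storage, but they cannot reach this rate. Indeed, let $\cA$ be an isometry and let the constraints say that $X=I/n$. Every matrix of rank at most $n/2$ has infeasibility at least $(2n)^{-1/2}$, so $\Omega(\eps^{-2})$ updates are needed; cf.~\cite{Jaggi}. A faster method must handle many directions in one pass without storing them.

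Lower bounds face a different obstacle. The classical arguments \cite{Nem92} track the subspace that an algorithm has queried. A streaming algorithm sees the whole input in its first pass, so there is no such subspace.

\subsection{Contributions}

We overcome both obstacles, and the resulting bounds match. Section~\ref{sec:model} defines the terms.

\begin{theorem}[Upper bound]\label{thm:upper}
Let $\eps,\zeta\in(0,1/2]$ and $r\ge1$. For every normalized instance of \eqref{eq:sdp}, with probability at least $3/4$, the algorithm \alg\ returns a $(1+\zeta)$-optimal rank-$r$ approximation of an $\eps$-optimal point. It makes
\[
O\big(\eps^{-1}\log^2(1/\eps)\log n\big)
\]
passes over the data, in any order, and it stores
\[
O\big(d\log(1/\eps)+rn/\zeta\big)+\poly(\eps^{-1}\log n)
\]
numbers.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Let $\eps\le c$ and $r\ge1$. Suppose that a randomized streaming algorithm uses $S\le c\,n^2\eps^4$ bits of storage. Suppose also that, for every normalized instance with $d\le n$, it returns a $2$-optimal rank-$r$ approximation of an $\eps$-optimal point with probability at least $1/2$. Then it makes at least $c/\eps$ passes. This holds even if $C=0$, the data have $O(\log n)$-bit entries, and the constraint matrices arrive one at a time.
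\end{theorem}

Fix $r$ and $\zeta$, let $d\le n$, and let $n$ exceed a fixed power of $1/\eps$. Then the optimal number of passes is $\tilde\Theta(1/\eps)$ for \emph{every} storage budget from $\tO(n)$ to $c\,n^2\eps^4$. Across this whole range, additional storage saves at most logarithmic factors. Theorem~\ref{thm:lower} also rules out fast high-accuracy solvers: with $n^{2-\gamma}$ bits, where $0<\gamma\le1$, accuracy $1/n$ requires $\Omega(n^{\gamma/4})$ passes.

\subsection{Roadmap}

Section~\ref{sec:model} fixes the computational model. Section~\ref{sec:iter} presents a primal--dual iteration with several anchors. Sections~\ref{sec:eig} and~\ref{sec:sketch} supply the linear algebra that implements it in a stream. Section~\ref{sec:alg} assembles the algorithm, and Section~\ref{sec:lower} derives the lower bounds. Section~\ref{sec:related} discusses earlier work. The appendices prove the supporting results.

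\subsection{Notation}

We write $\fn{\cdot}$ for the Frobenius norm and $\norm{\cdot}_*$ for the nuclear norm. The symbol $\norm{\cdot}$ is the $\ell_2$ norm of a vector or the spectral norm of a matrix, and $\norm{\cA}$ is the norm from Frobenius to $\ell_2$. In particular, $\fn{A_i}\le\norm{\cA}$. The star ${}^*$ denotes a transpose or adjoint, $[X]_r$ is a best rank-$r$ approximation, and $x_+=\max\{x,0\}$. Scalar functions act on symmetric matrices through the eigenvalues. We assume $n\ge2$.

\section{Semidefinite programming from a stream}\label{sec:model}

\subsection{Approximate solutions}

We adopt the computational goal of \cite{YTFUC}. A matrix $X\in\Delta_n$ is \emph{$\eps$-optimal} if $\norm{\cA X-b}\le\eps$ and $\ip{C}{X}\le p_\star+\eps$. A matrix $\widehat X$ of rank at most $r$ is a \emph{$(1+\zeta)$-optimal rank-$r$ approximation} of $X$ if
\[
\norm{X-\widehat X}_*\le(1+\zeta)\norm{X-[X]_r}_* .
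\]
It is convenient to measure both errors at once:
\[
\Err(X):=\ip{C}{X}-p_\star+2\norm{\cA X-b}.
\]
By \eqref{eq:saddle}, $\Err(X)\ge\norm{\cA X-b}\ge0$ on $\Delta_n$. Hence $\Err(X)\le\eps$ implies that $X$ is $\eps$-optimal. The function $\Err$ is $3$-Lipschitz in the Frobenius norm.

\subsection{Streaming presentation of the data}

The vector $b$ is given. The entries of $C,A_1,\dots,A_d$ arrive in a stream, each labeled by its position, and a \emph{pass} is one reading of the stream. Each of the three black-box operations in \cite{YTFUC}, namely $Cu$, $(\cA^*z)u$, and $\cA(uu^*)$, takes one pass.

For the lower bounds, an algorithm with $S$ bits is any machine with $2^S$ states. It may update its state by an arbitrary rule, it has free access to a random string, and its output is determined by its final state and that string. For the upper bound we count real numbers, as in \cite{YTFUC}. Section~\ref{sec:precision} explains why words of logarithmic length suffice.

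We use one observation throughout. A pass can evaluate $s$ linear functions of the data with $s$ accumulators, provided that the coefficients can be computed from memory.

\section{An anchored primal--dual iteration}\label{sec:iter}

\subsection{Gibbs matrices and spectral layers}

For symmetric $M$, let $\G(M):=e^{-M}/\tr e^{-M}\in\Delta_n$. Our primal iterates have this form with $M=\tau C+\cA^*v$, so we store them as pairs $(\tau,v)\in\R^{1+d}$.

Let $\D(X\|Z):=\tr X(\log X-\log Z)$ be the relative entropy. We recall the quantum Pinsker inequality \cite{Wat}: $\norm{X-Z}_*^2\le2\D(X\|Z)$ for $X,Z\in\Delta_n$. If $X=\G(M)$ and $Z=\G(N)$, then $\D(X\|Z)+\D(Z\|X)=\ip{X-Z}{N-M}$. Therefore
\begin{equation}\label{eq:gibbs}
\norm{\G(M)-\G(N)}_*\le\norm{M-N}.
\end{equation}

The difficulty is to evaluate $\cA X$ without forming $X$. We cut the spectrum of $X$ into layers. Fix an integer $J\ge1$, and define on $[0,1]$ the functions
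\[
\psi_j(x):=\min\{(x-2^{-j})_+,\,2^{-j}\}\quad(1\le j\le J),\qquad
\Psi(x):=\sum_{j=1}^J\psi_j(x)=(x-2^{-J})_+ .
\]

\begin{lemma}[Layers]\label{lem:layers}
Let $X,Z\in\Delta_n$ be positive definite.
\begin{enumerate}
\item $\operatorname{rank}\psi_j(X)\le2^j$ and $\fn{X-\Psi(X)}\le2^{-J/2}$.
\item $\fn{\psi(X)-\psi(Z)}\le\fn{X-Z}$ for $\psi\in\{\psi_1,\dots,\psi_J,\Psi\}$.
\item $\fn{\psi_j(X)-\psi_j(Z)}^2\le8\cdot2^{-j}\,\D(X\|Z)$.
\end{enumerate}
\end{lemma}

See Appendix~\ref{app:iter} for the proof. The lemma expresses the balance that drives the algorithm. Layer $j$ has rank up to $2^j$, so its exact image under $\cA$ costs about $2^j$ passes. But its squared movement is smaller by the same factor $2^j$. We will evaluate it exactly once in $2^j$ iterations, and estimate only its change in between.

\subsection{The iteration}\label{sec:iteration}

Set $\eta=1/30$. Let $p_j=2^{-j-1}$ for $1\le j\le J$, and let $p_0=1-\sum_{j\ge1}p_j\ge1/2$. We maintain \emph{anchors} $Z^j_t=\G(N^j_t)$ for $0\le j\le J$. Start with $N^j_0=0$, $X_0=I/n$, and $y_0=y_{-1}=0$. For $t=0,\dots,T-1$, perform three steps.

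\begin{enumerate}
\item \textbf{Primal step.} Set $X_{t+1}=\G(M_{t+1})$, where
\begin{equation}\label{eq:primal}
M_{t+1}=\sum_{j=0}^Jp_jN^j_t+\eta\big(C+\cA^*(2y_t-y_{t-1})\big).
\end{equation}
\item \textbf{Dual step.} Form an estimate $g_{t+1}$ of $\cA X_{t+1}$. Let $y_{t+1}$ be the projection of $y_t+\eta(g_{t+1}-b)$ onto the ball $\{\norm{y}\le2\}$.
\item \textbf{Anchor step.} For each $j$, toss a fresh coin. With probability $2^{-j}$ set $N^j_{t+1}=M_{t+1}$; otherwise set $N^j_{t+1}=N^j_t$.
\end{enumerate}
Note that $Z^0_t=X_t$. Since $7\eta\le1$, induction gives $\fn{M_t},\fn{N^j_t}\le T$.

\subsection{Convergence guarantee}

Let $\cF_t$ contain everything generated before the noise in $g_{t+1}$. Suppose that, for some $\beta\ge0$,
\begin{equation}\label{eq:est}
\begin{gathered}
g_{t+1}=\cA X_{t+1}+e_{t+1}+\xi_{t+1},\qquad\norm{e_{t+1}}\le\beta,\qquad\E[\xi_{t+1}\mid\cF_t]=0,\\
\E\big[\norm{\xi_{t+1}}^2\mid\cF_t\big]\le160\sum_{j=1}^J2^{-j}\,\D(X_{t+1}\|Z^j_t)+\beta .
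\end{gathered}
\end{equation}

\begin{proposition}[Convergence]\label{prop:conv}
For a normalized instance, under \eqref{eq:est}, the average $\bar X=T^{-1}\sum_{t=1}^TX_t$ satisfies
\[
\E\Err(\bar X)\le\frac{30\big((1+J/2)\log n+4\big)}{T}+5\beta .
\]
\end{proposition}

The proof is in Appendix~\ref{app:iter}. The pull toward anchor $j$ in \eqref{eq:primal} absorbs the variance from layer $j$. Each anchor adds only $\frac12\log n$ to the potential, however rarely it moves.

\section{Implicit eigenvectors}\label{sec:eig}

The layers involve polynomially many eigenvectors, and we have room for only a few. We therefore represent them implicitly. Call $W\in\R^{n\times k}$ \emph{implicit} if each entry is a linear function of the data whose coefficients can be computed from memory. A single pass can then evaluate a column of $W$, or any linear sketch of $W$.

\begin{lemma}[Implicit basis]\label{lem:basis}
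Let $F\ge1$ and $\delta\in(0,1/20]$. Let $M_1,\dots,M_q$ be linear combinations of the data matrices, with stored coefficients, such that $\fn{M_i}\le F$. One pass, with additional storage $\poly(qF/\delta)$, produces an implicit $W\in\R^{n\times k}$ with $k\le\poly(qF/\delta)$ and explicit symmetric $k\times k$ matrices $\Lambda_i$. With probability at least $1-\delta$, there is a matrix $W_0$ with orthonormal columns such that
\begin{equation}\label{eq:basis}
\norm{W-W_0}\le\delta\qquad\text{and}\qquad\norm{M_i-W_0\Lambda_iW_0^*}\le\delta\quad\text{for all }i .
\end{equation}
\end{lemma}

See Appendix~\ref{app:sketch} for the proof. To pass to Gibbs matrices, define the small matrices
\begin{equation}\label{eq:Gamma}
\Gamma_i:=\frac{e^{-\Lambda_i}}{n-k+\tr e^{-\Lambda_i}} .
\end{equation}
Assume \eqref{eq:basis} and $n\ge k+2^J$. On the orthogonal complement of the range of $W_0$, the eigenvalues of $\G(W_0\Lambda_iW_0^*)$ are at most $2^{-J}$. So, for $\psi\in\{\psi_1,\dots,\psi_J,\Psi\}$, we have $\psi(\G(W_0\Lambda_iW_0^*))=W_0\psi(\Gamma_i)W_0^*$. Now \eqref{eq:gibbs}, Lemma~\ref{lem:layers}(2), and $\fn{\psi(\Gamma_i)}\le1$ give
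\begin{equation}\label{eq:layerapprox}
\fn{W_0\psi(\Gamma_i)W_0^*-\psi(\G(M_i))}\le\delta,\qquad
\fn{W\psi(\Gamma_i)W^*-\psi(\G(M_i))}\le4\delta .
\end{equation}

\section{Sketching implicit matrices}\label{sec:sketch}

\subsection{Applying the constraint map}

Let $W$ be implicit and let $B$ be an explicit symmetric $k\times k$ matrix. We can compute $\cA(WBW^*)$ exactly in $2\operatorname{rank}B$ passes with $O(n+d)$ additional storage. For each eigenvector $c$ of $B$ with nonzero eigenvalue, one pass forms $w=Wc$ and another forms $\cA(ww^*)$. The next lemma gives an estimate in two passes, whatever the rank.

\begin{lemma}[Two-pass estimate]\label{lem:est}
Assume $\norm{\cA}\le1$. Two passes, with storage $O(d+k^2)$, produce a random vector $h$ with
\[
\E h=\cA(WBW^*)\qquad\text{and}\qquad\E\norm{h-\E h}^2\le8\norm{W}^4\fn{B}^2 .
\]
\end{lemma}

The proof, in Appendix~\ref{app:sketch}, compresses each eigenvector to a length that reflects its squared eigenvalue.

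\subsection{Reconstructing the solution}

As in \cite{YTFUC}, we recover the output from a Nystr\"om sketch.

\begin{fact}[{\cite[Thm.~4.1]{TYUC}}]\label{fact:nys}
Let $Y$ be a fixed psd matrix, let $\Omega\in\R^{n\times R}$ be standard normal, and put $\Phi=Y\Omega$. For $r<R-1$, the matrix $\widehat Y=[\Phi(\Omega^*\Phi)^\dagger\Phi^*]_r$ satisfies
\[
\E\norm{Y-\widehat Y}_*\le\Big(1+\frac{r}{R-r-1}\Big)\norm{Y-[Y]_r}_* .
\]
\end{fact}

\section{Semidefinite programming via \alg}\label{sec:alg}

\subsection{The algorithm}

Let $K$ be a sufficiently large absolute constant, and set
\[
J=\lceil2\log_2(K/\eps)\rceil,\quad T=\lceil KJ\eps^{-1}\log n\rceil,\quad\delta=\frac1{JT},\quad R=r+1+\lceil20r/\zeta\rceil .
\]
Let $k_{\max}=\poly(\eps^{-1}\log n)$ be the bound on $k$ in Lemma~\ref{lem:basis} with $q=J+1$ and $F=T$.

If $n<\max\{k_{\max}+2^J,R\}$, then $n\times n$ matrices fit within the storage bound of Theorem~\ref{thm:upper}. In that case we run Section~\ref{sec:iteration} with $g_{t+1}=\cA X_{t+1}$, at two passes per iteration, and return $[\bar X]_r$. Proposition~\ref{prop:conv} and Markov's inequality give the theorem. From now on, assume $n\ge\max\{k_{\max}+2^J,R\}$.

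The algorithm stores a vector $a^j\in\R^d$ for each anchor $j\ge1$. Initially $a^j=0$, which equals $\cA\psi_j(I/n)$. It draws a standard normal $\Omega\in\R^{n\times R}$ and sets $\Phi=0$. Iteration $t$ proceeds as follows.

\begin{enumerate}
\item Form the coefficients of $M_{t+1}$ by \eqref{eq:primal}.
\item Apply Lemma~\ref{lem:basis} to $M_{t+1},N^1_t,\dots,N^J_t$. Call the resulting matrices \eqref{eq:Gamma} $\Gamma,\Gamma^1,\dots,\Gamma^J$.
\item For all $j\ge1$ at once, with independent randomness, apply Lemma~\ref{lem:est} to $B_j=\psi_j(\Gamma)-\psi_j(\Gamma^j)$ to obtain $h^j$. Take the dual step with $g_{t+1}=\sum_{j=1}^J(a^j+h^j)$.
\item Take the anchor step. For each anchor $j\ge1$ that moves, compute $a^j=\cA(W\psi_j(\Gamma)W^*)$ exactly.
\item Let $Y_{t+1}=(1+\delta)^{-2}\,W\Psi(\Gamma)W^*$, and add $T^{-1}Y_{t+1}\Omega$ to $\Phi$.
\end{enumerate}
At the end, it returns $\widehat X=[\Phi(\Omega^*\Phi)^\dagger\Phi^*]_r$ in factored form.

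\subsection{Resource usage}

Steps 2 and 3 take three passes. Step 5 takes two, one for $W^*\Omega$ and one to apply $W$. Since $\Gamma$ is psd with trace at most one, $\psi_j(\Gamma)$ has rank at most $2^j$. Thus step 4 takes at most $\sum_j2^{-j}\cdot2^{j+1}=2J$ passes in expectation. We abort if the total exceeds $20(5+2J)T$, which happens with probability at most $1/20$. This is the pass bound in Theorem~\ref{thm:upper}.

The anchors and the vectors $a^j$ occupy $O(Jd)$ numbers. Step 3 needs $O(Jd+Jk^2)$, and steps 4 and 5 need $O(d+nR)$. Everything else has size $\poly(\eps^{-1}\log n)$. This is the storage bound.

\subsection{Proof of Theorem~\ref{thm:upper}}

It remains to check the output. If \eqref{eq:basis} fails in some iteration, imagine that we are handed $W=W_0=I$ and the exact matrices instead. The imagined run satisfies \eqref{eq:layerapprox} in every iteration. It differs from the real run with probability at most $T\delta\le1/20$, so we may analyze it.

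\paragraph{The gradient estimate.}
By \eqref{eq:layerapprox}, $a^j$ is within $4\delta$ of $\cA\psi_j(Z^j_t)$, and $\E[h^j\mid\cF_t]$ is within $8\delta$ of $\cA(\psi_j(X_{t+1})-\psi_j(Z^j_t))$. Summing over $j$ and using Lemma~\ref{lem:layers}(1), we see that the bias of $g_{t+1}$ is at most
\[
\beta:=2^{-J/2}+12J\delta\le13\eps/K .
\]
The first bound in \eqref{eq:layerapprox} and Lemma~\ref{lem:layers}(3) give
\[
\fn{B_j}^2\le\big(\fn{\psi_j(X_{t+1})-\psi_j(Z^j_t)}+2\delta\big)^2\le16\cdot2^{-j}\,\D(X_{t+1}\|Z^j_t)+8\delta^2 .
\]
The $h^j$ are conditionally independent, $8\norm{W}^4\le10$, and $80J\delta^2\le\beta$. So \eqref{eq:est} holds. Proposition~\ref{prop:conv} yields $\E\Err(\bar X)=O(\eps/K)$. For large $K$, Markov's inequality gives $\Err(\bar X)\le\eps/2$ with probability at least $19/20$.

\paragraph{The $\eps$-optimal point.}
The average $\bar Y=T^{-1}\sum_tY_t$ is psd and has trace at most one. Put
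\[
\tau=1-\tr\bar Y\qquad\text{and}\qquad X_\eps=\bar Y+(\tau/n)I\in\Delta_n .
\]
By \eqref{eq:layerapprox} and Lemma~\ref{lem:layers}(1), $\fn{Y_t-X_t}\le2^{-J/2}+7\delta$. Also $\fn{I/n}\le2^{-J/2}$. Hence $\fn{X_\eps-\bar X}=O(\eps/K)$, and $\Err(X_\eps)\le\eps$ on the event above.

\paragraph{The rank-$r$ approximation.}
We have $\Phi=\bar Y\Omega$, and $\bar Y$ is independent of $\Omega$. Let $\ell=\norm{\bar Y-[\bar Y]_r}_*$. Apply Fact~\ref{fact:nys} and Markov's inequality to the nonnegative excess $\norm{\bar Y-\widehat X}_*-\ell$. With probability at least $19/20$, we get $\norm{\bar Y-\widehat X}_*\le(1+\zeta)\ell$. Since $R\le n$, we have $(1+\zeta)(1-r/n)\ge1$. Therefore
\[
\norm{X_\eps-\widehat X}_*\le(1+\zeta)\ell+\tau\le(1+\zeta)\big(\ell+\tau(1-r/n)\big)=(1+\zeta)\norm{X_\eps-[X_\eps]_r}_* .
\]
The four failure events have total probability at most $1/5$. \qed

\subsection{Finite precision}\label{sec:precision}

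The algorithm does not hide information in long words. Suppose that the data have entries of logarithmic length. Every stored number is then polynomially bounded; the construction in Lemma~\ref{lem:basis} discards small singular values for this reason. Rounding the dual vectors, the coefficients in \eqref{eq:primal}, and the sketches to $O(\log(nd/(\eps\zeta)))$ bits adds an inverse-polynomial term to each inequality above and in Appendix~\ref{app:iter}. Those inequalities are summed rather than composed, so the errors do not compound.

The pseudoinverse in the reconstruction needs the usual shift. Replace $\bar Y$ by $(1-\eps/K)\bar Y+\eps I/(Kn)$, whose sketch is available from $\Phi$ and $\Omega$. Then $\Omega^*\bar Y\Omega$ has a polynomially bounded inverse with high probability. The error of the truncated Nystr\"om approximation is a difference of traces, so it is stable under small perturbations. Finally, $\ell\ge\eps/(2K)$ after the shift, so an inverse-polynomial additive error only changes $\zeta$ by a constant factor.

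\section{Lower bounds}\label{sec:lower}

\subsection{A chain of rotations}

Let $U_1,\dots,U_L$ be independent Haar matrices in $\mathrm{SO}(w)$, where $w\ge3$. Let $x_0\in\R^w$ be the first coordinate vector, and define $x_k=U_kx_{k-1}$. A stream is \emph{split} if its first part depends only on the $U_k$ with odd $k$, and its second part depends only on those with even $k$. One pass over a split stream can advance two steps along the chain. The next result says that little more is possible.

\begin{proposition}[Rotation chain]\label{prop:chain}
Suppose that a randomized algorithm with $S$ bits makes at most $L/4$ passes over a split stream and outputs $\hat x_1,\dots,\hat x_L$. Then, for an absolute constant $C_0$,
\[
\mathbb{P}\Big\{\sum_{k=1}^L\norm{\hat x_k-x_k}^2\le L/8\Big\}\le\frac{2C_0L\sqrt S}{w}+\frac2{\sqrt w}.
\]
\end{proposition}

The proof is in Appendix~\ref{app:chain}. Given the dimension $n$, we take $w=\lfloor(n-1)/L\rfloor$. If $1\le S\le c'n^2/L^4$ for a small absolute constant $c'$, then the probability above is less than $1/2$.

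\subsection{Proof of Theorem~\ref{thm:lower}}

\paragraph{The instance.}
Let $L$ be the largest power of four with $L\le1/(85\eps)$. For small $c$, we have $L\ge4$ and $S\le c'n^2/L^4$. Round the entries of $(1-\eps/2)U_k$ to $O(\log n)$ bits, obtaining $V_k$ with $\norm{V_k}\le1$ and $\norm{V_k-U_k}\le\eps$.

Index the coordinates by $0$, then $L$ blocks of size $w$, then any leftover coordinates. For a symmetric matrix $X$, let $u_k\in\R^w$ be block $k$ of column $0$. Write $u=(u_1,\dots,u_L)$ and $u_0=X_{00}\,x_0/\sqrt L$. Take $C=0$ and impose the $Lw+1\le n$ constraints
\begin{equation}\label{eq:hard}
\tfrac12X_{00}=\tfrac14\qquad\text{and}\qquad\tfrac12(u_k-V_ku_{k-1})=0\quad(1\le k\le L).
\end{equation}
Each constraint involves at most one $V_k$. Listing the constraints with odd $k$ first gives a split stream.

The instance is normalized. First,
\[
\norm{\cA X}^2\le\tfrac14\big(2X_{00}^2+4\norm{u}^2\big)\le\fn{X}^2 .
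\]
Next, the solution $u$ of \eqref{eq:hard} has $\norm{u}\le1/2$. So the psd matrix
$\left[\begin{smallmatrix}1/2&u^*\\u&2uu^*\end{smallmatrix}\right]$
has trace at most one. Adding the missing trace to a diagonal entry other than $X_{00}$ gives a feasible point. Since $C=0$, \eqref{eq:saddle} holds with $y_\star=0$.

\paragraph{Approximate solutions reveal the chain.}
Let $X$ be $\eps$-optimal, and put $u^\circ_k=x_k/(2\sqrt L)$. Then $\norm{u_0-u_0^\circ}\le2\eps/\sqrt L$, and the residuals $\rho_k=u_k-V_ku_{k-1}$ satisfy $\sum_k\norm{\rho_k}\le2\eps\sqrt L$. Moreover,
\[
\norm{u_k-u_k^\circ}\le\norm{u_{k-1}-u_{k-1}^\circ}+\frac{\eps}{2\sqrt L}+\norm{\rho_k}.
\]
Summing gives $\norm{u_k-u^\circ_k}\le3\eps\sqrt L$ for each $k$. Thus $\norm{u-u^\circ}\le\theta:=3\eps L$, where $u^\circ=(u^\circ_1,\dots,u^\circ_L)$ has norm $1/2$.

Let $v$ be column $0$ of $X$. Since $X\succeq vv^*/X_{00}$,
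\[
\lambda_{\max}(X)\ge X_{00}+\norm{u}^2/X_{00}\ge2\norm{u}\ge1-2\theta .
\]
Hence $\norm{X-[X]_r}_*\le2\theta$. A $2$-optimal rank-$r$ approximation $\widehat X$ therefore has $\norm{X-\widehat X}_*\le4\theta$, and the blocks $\hat u$ of its column $0$ satisfy $\norm{\hat u-u^\circ}\le5\theta$. With $\hat x_k=2\sqrt L\,\hat u_k$,
\[
\sum_{k=1}^L\norm{\hat x_k-x_k}^2\le100\,\theta^2L=900\,\eps^2L^3\le L/8 .
\]
By Proposition~\ref{prop:chain}, success with probability $1/2$ requires more than $L/4\ge1/(1360\,\eps)$ passes. \qed

\subsection{Proof of Theorem~\ref{thm:krylov}}

For $z=(s,z_1,\dots,z_L)\in\R\times(\R^w)^L$, put $z_0=sx_0$ and
\[
Q(z)=\sum_{k=1}^L\norm{z_k-U_kz_{k-1}}^2 .
\]
The matrix of this quadratic form has norm at most $4$ and smallest eigenvalue $0$. Its diagonal blocks are fixed, and each off-diagonal block depends on one $U_k$. So it can be presented as a split stream. We pad with an identity block to reach dimension $n$. Telescoping and Cauchy--Schwarz give
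\begin{equation}\label{eq:poincare}
\sum_{k=1}^L\norm{z_k-sx_k}^2\le L^2Q(z).
\end{equation}

For the first claim, let $H$ be the matrix of $Q/5$, and let $L=\lfloor(1000\,\eps)^{-1/2}\rfloor$. A solution of \eqref{eq:eig} has $L^2Q(z)\le1/200$, and its padding coordinates have squared norm at most $\eps$. By \eqref{eq:poincare}, $|s|\sqrt{L+1}\ge0.9$. So the vectors $\hat x_k=z_k/s$ satisfy $\sum_k\norm{\hat x_k-x_k}^2\le(L+1)/162\le L/16$.

For the second claim, let $L=\lfloor\sqrt{\kappa/5}\rfloor$. Minimizing $Q$ subject to $s=1$ is a linear system with solution $(x_1,\dots,x_L)$. By \eqref{eq:poincare} with $s=0$, its matrix has eigenvalues in $[L^{-2},4]$. Relative error $1/4$ gives $\sum_k\norm{\hat x_k-x_k}^2\le L/16$.

In both cases there is enough slack to round the data to $O(\log n)$ bits and keep the error below $L/8$. Proposition~\ref{prop:chain} then forces more than $L/4$ passes. \qed

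\section{Related work}\label{sec:related}

\subsection{Low-storage SDP solvers}

The model problem, the computational goal, and the use of a Nystr\"om sketch come from \cite{YTFUC}. The exponent $5/2$ also appears for sketched matrix multiplicative weights \cite{BBN,CDST}. These methods use only matrix--vector products, and they need only a spectral-norm bound on the cost matrix. Our algorithm uses stronger passes and the Frobenius scaling.

Song, Ye, and Zhang \cite{SYZ} give a streaming interior-point method with $\tO(\sqrt n)$ passes and $\tO(n^2+d^2)$ storage. Assadi et al.~\cite{AJJST} obtain $\tO(1/\eps)$ passes in linear storage for a class of linear programs. We know of no earlier SDP algorithm that combines this pass count with near-optimal storage.

\subsection{Variance reduction and sketching}

The extrapolation in \eqref{eq:primal} is due to Chambolle and Pock \cite{CP}. Absorbing the variance of a difference estimator by pulling toward one anchor is the method of Carmon et al.~\cite{CJST} and of Alacaoglu and Malitsky \cite{AM}; the latter also move the anchor at random times. Lee and Padmanabhan \cite{LP} combine rare accurate evaluations of a matrix exponential with cheap estimates of its change. Treating large eigenvalues exactly and small ones by sampling is the idea behind Hutch++ \cite{Hutch}.

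What we add is one anchor for each spectral layer, at a rate matched to the rank of the layer, together with Lemma~\ref{lem:est}. Lemma~\ref{lem:basis} assembles standard tools \cite{HMT,Woo,AN}.

\subsection{Lower bounds}

The rates in Theorems~\ref{thm:krylov} and~\ref{thm:lower} have classical counterparts for algorithms restricted to matrix--vector queries \cite{Nem92,SER}; see \cite{DEM} for recent sharp bounds. Our instances are block versions of the familiar path-like ones. Arjevani and Shamir \cite{AS} prove a $\sqrt\kappa$ round bound for distributed optimization under a structural assumption on the local computations. Memory--query tradeoffs for convex optimization \cite{MSSV,MNS} restrict the algorithm to a first-order oracle. Polynomial pass bounds are known for some combinatorial problems \cite{ACK}.

Proposition~\ref{prop:chain} is a continuous form of pointer chasing, and its induction follows Nisan and Wigderson \cite{NW} and Yehudayoff \cite{Yeh}. The new ingredient is to measure knowledge of the pointer by a transport distance. Rotations preserve that distance, so the errors add along the chain instead of multiplying.

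\section{Conclusion}

For the normalized model problem, the rate $1/t$ can be guaranteed with near-optimal storage when $t$ counts passes. No algorithm with substantially subquadratic storage can improve on it.

The upper bound has real limitations. Each pass spends a polynomial in $1/\eps$ operations per entry, and the additive storage term is a large polynomial. We have not implemented the method, and it does not explain the behavior of \sCGAL\ itself. It also relies on the bound $\fn{C}\le1$. For MaxCut, this scaling pushes useful values of $\eps$ below $n^{-1/2}$, where the additive term dominates. If only the spectral norm of $C$ is bounded, Theorem~\ref{thm:lower} still applies, but we do not have a matching algorithm. The lower bounds concern algorithms that return a solution; we do not treat the estimation of the optimal value alone.

\appendix

\section{Analysis of the iteration}\label{app:iter}

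\subsection{Proof of Lemma~\ref{lem:layers}}

Let $(\lambda_a,u_a)$ and $(\mu_b,v_b)$ be the eigenpairs of $X$ and $Z$. At most $2^j$ of the $\lambda_a$ exceed $2^{-j}$, and $\sum_a\min\{\lambda_a,2^{-J}\}^2\le2^{-J}$. This proves (1).

The weights $\omega_{ab}=\ip{u_a}{v_b}^2$ are doubly stochastic. Expanding the traces gives, for every function $\psi$,
\begin{align*}
\fn{\psi(X)-\psi(Z)}^2&=\sum_{a,b}\omega_{ab}\big(\psi(\lambda_a)-\psi(\mu_b)\big)^2,\\
\D(X\|Z)&=\sum_{a,b}\omega_{ab}\big(\lambda_a\log(\lambda_a/\mu_b)-\lambda_a+\mu_b\big).
\end{align*}
Part (2) follows because $\psi_j$ and $\Psi$ are $1$-Lipschitz. The function $s\mapsto\psi_j(s^2)$ is constant for $s^2\ge2^{1-j}$, so its Lipschitz constant is at most $2\cdot2^{(1-j)/2}$. Using $\log x\ge1-1/x$ at $x=\sqrt{\lambda/\mu}$, we obtain
\[
\big(\psi_j(\lambda)-\psi_j(\mu)\big)^2\le8\cdot2^{-j}(\sqrt\lambda-\sqrt\mu)^2\le8\cdot2^{-j}\big(\lambda\log(\lambda/\mu)-\lambda+\mu\big).
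\]
This proves (3). \qed

\subsection{Proof of Proposition~\ref{prop:conv}}

Write $r_t=\cA X_t-b$, $s_t=y_t-y_{t-1}$, and $H_t=C+\cA^*(y_t+s_t)$. Abbreviate $\D^j_t=\D(X_{t+1}\|Z^j_t)$. Sums over $t$ run from $0$ to $T-1$. Since $\cA(X_{t+1}-X_\star)=r_{t+1}$, every $y$ satisfies
\begin{equation}\label{eq:split}
\ip{C}{X_{t+1}}-p_\star+\ip{y}{r_{t+1}}
=\ip{H_t}{X_{t+1}-X_\star}+\ip{y-y_{t+1}}{r_{t+1}}+\ip{s_{t+1}-s_t}{r_{t+1}} .
\end{equation}
If we sum the left side over $t$ and maximize over $\norm{y}\le2$, we obtain $T\Err(\bar X)$. We bound the three terms on the right in turn.

\subsubsection{The primal step}

By \eqref{eq:primal}, $\eta H_t=\sum_jp_j(\log Z^j_t-\log X_{t+1})$ plus a multiple of $I$. Both $X_{t+1}$ and $X_\star$ have trace one, so
\[
\eta\ip{H_t}{X_{t+1}-X_\star}=\sum_{j=0}^Jp_j\big[\D(X_\star\|Z^j_t)-\D(X_\star\|X_{t+1})-\D^j_t\big].
\]
The anchor step gives
\[
\E\big[\D(X_\star\|Z^j_t)-\D(X_\star\|X_{t+1})\big]=2^j\,\E\big[\D(X_\star\|Z^j_t)-\D(X_\star\|Z^j_{t+1})\big].
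\]
These differences telescope. We have $\D(X_\star\|I/n)\le\log n$ and $\sum_j2^jp_j\le1+J/2$. Hence
\begin{equation}\label{eq:A1}
\eta\,\E\sum_t\ip{H_t}{X_{t+1}-X_\star}\le(1+J/2)\log n-\E\sum_t\sum_{j=0}^Jp_j\D^j_t .
\end{equation}

\subsubsection{The dual step}

For $\norm{y}\le2$, the projection satisfies
\[
\eta\ip{g_{t+1}-b}{y-y_{t+1}}\le\tfrac12\norm{y-y_t}^2-\tfrac12\norm{y-y_{t+1}}^2-\tfrac12\norm{s_{t+1}}^2 .
\]
Now $r_{t+1}=g_{t+1}-b-e_{t+1}-\xi_{t+1}$. The bias contributes at most $4\eta\beta$. The noise contributes
\[
\eta\ip{\xi_{t+1}}{y_{t+1}-y}\le\tfrac14\norm{s_{t+1}}^2+\eta^2\norm{\xi_{t+1}}^2+\eta\ip{\xi_{t+1}}{y_t}-\eta\ip{\xi_{t+1}}{y}.
\]
The third term has mean zero. The sum of the fourth term over $t$ is at most $1+\eta^2\norm{\sum_t\xi_{t+1}}^2$, uniformly in $y$. The $\xi_t$ are martingale differences, and $\frac12\norm{y-y_0}^2\le2$. Therefore
\begin{equation}\label{eq:A2}
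\eta\,\E\max_{\norm{y}\le2}\sum_t\ip{y-y_{t+1}}{r_{t+1}}
\le3+4\eta\beta T+\E\sum_t\big[2\eta^2\norm{\xi_{t+1}}^2-\tfrac14\norm{s_{t+1}}^2\big].
\end{equation}

\subsubsection{The extrapolation}

Since $s_0=0$, summation by parts gives
\[
\sum_t\ip{s_{t+1}-s_t}{r_{t+1}}=\ip{s_T}{r_T}-\sum_t\ip{s_t}{r_{t+1}-r_t}.
\]
We have $\norm{s_T}\le4$ and $\norm{r_T}\le2$. By Pinsker's inequality, $\norm{r_{t+1}-r_t}^2\le2\D^0_t$. Thus
\begin{equation}\label{eq:A3}
\eta\sum_t\ip{s_{t+1}-s_t}{r_{t+1}}\le1+\sum_t\big[\tfrac14\norm{s_t}^2+2\eta^2\D^0_t\big].
\end{equation}

\subsubsection{Combining the bounds}

Add \eqref{eq:A1}, \eqref{eq:A2}, and \eqref{eq:A3}, and insert the variance bound from \eqref{eq:est}. The terms in $s_t$ have a nonpositive sum. The coefficient of $\D^0_t$ is $2\eta^2-p_0\le0$. For $j\ge1$, the coefficient of $\D^j_t$ is $320\eta^22^{-j}-2^{-j-1}\le0$. What remains is
\[
\eta T\,\E\Err(\bar X)\le(1+J/2)\log n+4+(4\eta+2\eta^2)\beta T .
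\]
Divide by $\eta T$. \qed

\section{Analysis of the sketches}\label{app:sketch}

\subsection{CountSketch}

Let $m$ be a power of two. A CountSketch \cite{CCF} is a matrix $\Theta\in\R^{m\times n}$ whose column $i$ has the single nonzero entry $\sigma_i$ in row $\pi(i)$. The signs $\sigma_i$ are uniform and four-wise independent. The rows $\pi(i)$ are uniform, pairwise independent, and independent of the signs. The matrix is specified by a seed of $O(\log(mn))$ bits.

For vectors $u,v$, we have $u^*(\Theta^*\Theta-I)v=\sum_{i\ne l}\sigma_i\sigma_l\mathbf 1\{\pi(i)=\pi(l)\}u_iv_l$. This quantity has mean zero and second moment $m^{-1}\sum_{i\ne l}(u_i^2v_l^2+u_iv_iu_lv_l)\le2\norm{u}^2\norm{v}^2/m$. Summing over columns gives
\begin{equation}\label{eq:amm}
\E\fn{A^*(\Theta^*\Theta-I)B}^2\le\frac2m\fn{A}^2\fn{B}^2\qquad\text{for fixed matrices }A,B .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:basis}}

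Put $\gamma=\delta/(8F)$. Draw independent CountSketches $\Theta_0$ with $m_0$ rows and $\Theta_1,\Theta_2,\Theta_3$ with $m$ rows. The matrix $Y=[M_1\Theta_0^*,\dots,M_q\Theta_0^*]$ is implicit. In one pass, compute $\Theta_1Y$, $\Theta_2Y$, $\Theta_3Y$, and all $\Theta_2M_i\Theta_3^*$.

Let the columns of $V_1$ be the right singular vectors of $\Theta_1Y$ with singular value at least $\gamma$, and collect these singular values in a diagonal matrix $\Sigma_1$. Complete $V_1$ to an orthogonal matrix $[V_1,V_2]$. Define
\[
W=YV_1\Sigma_1^{-1},\qquad\Lambda_i=\text{the symmetric part of }(\Theta_2W)^*(\Theta_2M_i\Theta_3^*)(\Theta_3W).
\]
Choose $m_0$, and then $m$, to be large polynomials in $qF/\delta$. By \eqref{eq:amm} and Markov's inequality, the following events hold together with probability at least $1-\delta$.
\begin{enumerate}
\item[(a)] $\norm{M_i\Theta_0^*\Theta_0M_i-M_i^2}\le\gamma^2$ for each $i$.
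\item[(b)] $\big|\norm{\Theta_1x}^2-\norm{x}^2\big|\le\gamma\norm{x}^2$ on the range of $Y$.
\item[(c)] $\norm{\Lambda_i-W^*M_iW}\le\gamma$ for each $i$.
\end{enumerate}
For (b), apply \eqref{eq:amm} to an orthonormal basis of the range, which has dimension at most $qm_0$. For (c), condition on $\Theta_0,\Theta_1$ and on (b), which gives $\fn{W}^2\le2qm_0$. Then apply \eqref{eq:amm} once to $\Theta_3$ and once to $\Theta_2$.

The columns of $\Theta_1W$ are orthonormal. By (b), the singular values of $W$ are within $\gamma$ of one, so its polar factor $W_0$ satisfies $\norm{W-W_0}\le\gamma$. Let $P=W_0W_0^*$. Then $(I-P)YV_1=0$, and (b) gives $\norm{YV_2}^2\le2\gamma^2$. By (a), $M_i^2\preceq YY^*+\gamma^2I$. Hence $\norm{(I-P)M_i}^2\le3\gamma^2$, and so $\norm{M_i-PM_iP}\le4\gamma$. Finally, (c) gives $\norm{\Lambda_i-W_0^*M_iW_0}\le\gamma+3\gamma F$. The total error is at most $8\gamma F=\delta$. \qed

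\subsection{Proof of Lemma~\ref{lem:est}}

We may assume $B\ne0$. Let $(\lambda_a,c_a)$ be the orthonormal eigenpairs of $B$, and put $w_a=Wc_a$. Let $m_a$ be the least power of two with
\[
m_a\ge d\,\lambda_a^2/\fn{B}^2+\sqrt d .
\]
Then $\sum_am_a\le2(d+k\sqrt d)=O(d+k^2)$. Draw independent CountSketches $\Theta_a,\Theta_a'$ with $m_a$ rows.

The first pass computes all $\Theta_aw_a$ and $\Theta_a'w_a$. After it, each entry of $\hat w_a=\Theta_a^*\Theta_aw_a$ and of $\hat w_a'=\Theta_a'^*\Theta_a'w_a$ can be computed from memory. The second pass accumulates
\[
h_i=\sum_a\lambda_a\,\hat w_a^*A_i\hat w_a'\qquad(1\le i\le d).
\]

The errors $\xi_a=\hat w_a-w_a$ and $\xi_a'=\hat w_a'-w_a$ are independent and centered. By \eqref{eq:amm}, their covariances are at most $(2\norm{W}^2/m_a)I$. So $h$ is unbiased. Its error is a sum of the uncorrelated terms $\lambda_a\xi_a^*A_iw_a$, $\lambda_aw_a^*A_i\xi_a'$, and $\lambda_a\xi_a^*A_i\xi_a'$. Therefore
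\[
\E\norm{h-\E h}^2\le\sum_a\lambda_a^2\Big[\frac{4\norm{W}^2}{m_a}\sum_{i=1}^d\norm{A_iw_a}^2+\frac{4\norm{W}^4}{m_a^2}\sum_{i=1}^d\fn{A_i}^2\Big].
\]
For the first term, use $\lambda_a^2/m_a\le\fn{B}^2/d$ and $\sum_{a,i}\norm{A_iw_a}^2=\sum_i\fn{A_iW}^2\le d\norm{W}^2$. For the second, use $m_a^2\ge d\ge\sum_i\fn{A_i}^2$. Each term contributes at most $4\norm{W}^4\fn{B}^2$. \qed

\section{Analysis of the rotation chain}\label{app:chain}

\subsection{Rotating a nearly uniform vector}

Let $\KL(\nu)$ denote the relative entropy of a law $\nu$ on $\mathrm{SO}(w)$ with respect to Haar measure. We use the transport inequality for this group. It follows from the logarithmic Sobolev inequality \cite[Thm.~5.16]{Mec} and the theorem of Otto and Villani \cite{OV}.

\begin{fact}\label{fact:transport}
There is an absolute constant $C_0$ such that, for $w\ge3$, every $U\sim\nu$ can be coupled with a Haar matrix $U'$ so that $\E\fn{U-U'}\le C_0\sqrt{\KL(\nu)/w}$.
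\end{fact}

Let $\sigma$ be the uniform measure on the unit sphere of $\R^w$. For a law $\mu$ on the sphere, define
\[
\dev(\mu):=\sup\Big\{\int\phi\,d\mu-\int\phi\,d\sigma:\ \phi\text{ is $1$-Lipschitz}\Big\}.
\]
Let $f_\nu(x)$ be the value of $\dev$ at the law of $Ux$, where $U\sim\nu$.

\begin{lemma}\label{lem:step}
For all $\mu$ and $\nu$, we have $\int f_\nu\,d\mu\le\dev(\mu)+C_0\sqrt{\KL(\nu)}/w$.
\end{lemma}

\begin{proof}
Since $\norm{Ux-Ux'}=\norm{x-x'}$, the function $f_\nu$ is $1$-Lipschitz. So $\int f_\nu\,d\mu\le\dev(\mu)+\int f_\nu\,d\sigma$. Use the coupling in Fact~\ref{fact:transport}. For each $x$, the vector $U'x$ has law $\sigma$, so $f_\nu(x)\le\E\norm{(U-U')x}$. Averaging over $x\sim\sigma$ gives $\int f_\nu\,d\sigma\le\E\fn{U-U'}/\sqrt w$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:chain}}

\subsubsection{From passes to messages}

It suffices to treat each fixed random string. Alice holds the $U_k$ with odd $k$, and Bob holds the rest. They simulate the algorithm by sending its state at the end of each part of the stream. Alice sends the odd-numbered messages, so message $k$ comes from the owner of $U_k$.

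Let $\Pi_k$ denote the first $k$ messages, where messages after the last are empty. Let $\Pi$ be the whole transcript. It contains at most $L/2$ messages, so its entropy is at most $LS/2$. It also determines the output.

\subsubsection{One step of the chain}

Let $\mathcal G_k$ be the $\sigma$-field generated by $\Pi_{k-1}$ and $U_1,\dots,U_{k-1}$. Let $\mu_k$ be the conditional law of $x_k$ given $\mathcal G_k$, and put $\delta_k=\E\dev(\mu_k)$. Then $\delta_1=0$.

The inputs that produce a given partial transcript form a product of a set of Alice's inputs and a set of Bob's inputs. The $U_i$ are independent, so the two players' inputs remain independent given $\mathcal G_k$. To pass from $\mathcal G_k$ to $\mathcal G_{k+1}$, we reveal $U_k$ and message $k$. Given $\mathcal G_k$, both depend on the input of one player, while $U_{k+1}$ belongs to the other. Hence $U_{k+1}$ has the same conditional law $\nu_k$ given $\mathcal G_{k+1}$ as given $\mathcal G_k$.

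The vector $x_k$ is $\mathcal G_{k+1}$-measurable, so $\dev(\mu_{k+1})=f_{\nu_k}(x_k)$. The law $\nu_k$ is $\mathcal G_k$-measurable. Conditioning on $\mathcal G_k$ and applying Lemma~\ref{lem:step}, we get
\begin{equation}\label{eq:rec}
\delta_{k+1}=\E\int f_{\nu_k}\,d\mu_k\le\delta_k+\frac{C_0}{w}\sqrt{\E\KL(\nu_k)} .
\end{equation}

\subsubsection{The information budget}

Write $\mathsf I$ for mutual information. Since $U_{k+1}$ is independent of $U_1,\dots,U_k$,
\[
\E\KL(\nu_k)=\mathsf I(U_{k+1};\Pi_k\mid U_1,\dots,U_k)\le\mathsf I(U_{k+1};\Pi\mid U_1,\dots,U_k).
\]
By the chain rule, these terms sum to at most the entropy of $\Pi$, which is at most $LS/2$. Summing \eqref{eq:rec} and using Cauchy--Schwarz gives
\[
\delta_k\le C_0L\sqrt S/w\qquad\text{for all }k\le L .
\]

\subsubsection{The output}

Let $v_k$ be the projection of $\hat x_k$ onto the unit ball, so that $\norm{v_k-x_k}\le\norm{\hat x_k-x_k}$. For $k>L/2$, the vector $v_k$ is $\mathcal G_k$-measurable. The function $x\mapsto\ip{v_k}{x}_+$ is $1$-Lipschitz, and its $\sigma$-mean is at most $w^{-1/2}$. Therefore
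\[
\E\ip{v_k}{x_k}_+\le\delta_k+w^{-1/2}\qquad(k>L/2).
\]
Suppose that $\sum_k\norm{\hat x_k-x_k}^2\le L/8$. There are at least $L/2$ indices $k>L/2$, so the average of $\norm{v_k-x_k}$ over them is at most $1/2$. Since $\ip{v_k}{x_k}\ge1-\norm{v_k-x_k}$, the average of $\ip{v_k}{x_k}_+$ is then at least $1/2$. Markov's inequality completes the proof. \qed

\end{document}
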